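\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,bm,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathrm D}\newcommand{\Dn}{\widehat{\mathrm D}}
\newcommand{\bE}{\mathbf E}\newcommand{\bH}{\mathbf H}\newcommand{\bJ}{\mathbf J}
\newcommand{\bT}{\mathbf T}\newcommand{\bu}{\mathbf u}\newcommand{\bj}{\mathbf j}
\newcommand{\bg}{\mathbf g}\newcommand{\bv}{\mathbf v}\newcommand{\by}{\bm y}
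\newcommand{\sH}{\mathsf H}\newcommand{\sV}{\mathsf V}\newcommand{\sW}{\mathsf W}
\newcommand{\sJ}{\mathsf J}\newcommand{\sQ}{\mathsf Q}\newcommand{\sR}{\mathsf R}
\newcommand{\sB}{\mathsf B}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}\newcommand{\fc}{\mathfrak c}\newcommand{\fs}{\mathfrak s}
\newcommand{\ii}{\imath}\newcommand{\dd}{\mathrm d}\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{\mathbf{curl}}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Universal field statistics in uncertain cavities]{Universal Field Statistics\\
in Electromagnetic Cavities of Uncertain Shape}
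\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the probability law of the time-harmonic electromagnetic field in a
perfectly conducting cavity of uncertain shape, at high frequency and with small or
vanishing losses. The nominal domain is a generic rectangular box whose size, in
wavelengths, is of order $L$. Three of its walls carry Gaussian roughness of height
$L^{\gamma-1}$. For $0<\gamma\le10^{-3}$ we prove that, as $L\to\infty$, the impedance
matrix of any finite family of antennas converges in distribution to the random
coupling model of statistical electromagnetics. The eigenfrequencies have GOE
statistics, and the modes converge to isotropic Gaussian waves which are independent
of each other and of the eigenfrequencies. For $\gamma<0$ the roughness has no effect in
the limit, so the threshold $\gamma=0$ is sharp. The proof uses the arithmetic of the box
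spectrum to reduce the pulled-back Maxwell system to a random matrix with
independent blocks.
\end{abstract}
\maketitle

\section{Introduction}
Domain uncertainty quantification (UQ) in electromagnetics asks for the distribution of
the field in a cavity of random shape. At a fixed frequency and with a lossy filling,
Aylwin, Jerez-Hanckes, Schwab and Zech \cite{AJSZ20,AJSZ22} approximate this field and
its mean on sparse grids, at rates which do not depend on the number of shape
parameters. Their constants are not uniform as the frequency grows or the losses
vanish. Reverberation chambers and other metallic enclosures operate in that
regime, where moving the walls by a small fraction of a wavelength mixes many
resonances.

Engineers therefore replace computation by a statistical model. The
\emph{random coupling model} \cite{ZAO,Gradoni} asserts that the impedance matrix of a
family of antennas is distributed as $-\ii$ times
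\begin{equation}\label{eq:rcm}
\cG^{\rm RCM}(z)=\Re\cG^{\rm rad}+\frac1\pi\lim_{R\to\infty}\sum_{|\xi_i|\le R}
\frac{\bg_i\bg_i^\top}{\xi_i-z}.
\end{equation}
Here $\cG^{\rm rad}$ describes the same antennas in free space. The $\xi_i$ form the bulk
eigenvalue process of the Gaussian orthogonal ensemble (GOE), and the $\bg_i$ are
independent Gaussian vectors with covariance $\Im\cG^{\rm rad}$. The real and imaginary
parts of $z$ are the detuning and the damping, in units of the mean spacing of the
eigenfrequencies.

We derive \eqref{eq:rcm} from Maxwell's equations for a box with weakly rough walls
(Theorem~\ref{thm:main}). The shape is the only source of randomness, and the lossless
case is included. We also locate the onset of this law (Theorem~\ref{thm:below}). In a
box of fixed size at wavenumber $k$, it occurs at roughness height $k^{-2+o(1)}$.

\subsection{Previous work}
The rates in \cite{AJSZ20,AJSZ22} rest on the holomorphic dependence of the field on
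the shape \cite{JSZ}. Frequency-explicit versions of this property are known for
acoustic problems \cite{HSS,HDP}. These results concern the approximation of the
shape-to-solution map and do not identify the law of the solution.

The statistical theory begins with hypotheses. Hill \cite{Hill} models the field as a
random superposition of plane waves. The random coupling model combines the
conjecture of Bohigas, Giannoni and Schmit \cite{BGS} on eigenvalues with that of
Berry \cite{Berry} on eigenfunctions, and assumes the two to be independent. See
\cite{Gradoni,FS} for its consequences and for experiments. Frahm and Shepelyansky
\cite{FrSh} predicted random matrix behaviour in weakly rough planar billiards. We
know of no earlier derivation of \eqref{eq:rcm} from Maxwell's equations.

Among rigorous results, Aizenman and Warzel \cite{AW} explain why the boundary values of
scalar Herglotz functions are so often Cauchy distributed. Moy \cite{Moy} treats smoothed
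spectral statistics of randomly perturbed Schr\"odinger operators. For the Laplacian in a
smooth generic box the pair correlation is Poissonian \cite{KMW}. The closest result is
that of Yang and Yin \cite{YY}, who build on preprints of OpenAI to prove GOE statistics and
quantum unique ergodicity for the lattice Anderson model on large tori. There the
randomness is a potential which fills the volume, and its strength may vary over a much
wider range than ours.

Our reduced matrix is a block version of the Rosenzweig--Porter model, which is studied in
\cite{LSY,vSW,Benigni,CEH}. The covariances of its blocks may degenerate, so we analyze it
directly, with tools that are due to others. These are the characteristic flow of von
Soosten and Warzel \cite{vSW}, the two-resolvent approach to eigenstate thermalization
\cite{CES,ER}, and the loop equation criterion of Bourgade and Huang \cite{BH}. Loop
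equations are also derived from an ergodicity estimate in \cite{Poly}. Averaging over
the coefficients of a quadratic form goes back to Sarnak \cite{Sarnak}, and the absence of
additive relations between lattice points was used by Bourgain \cite{Bourgain} to
produce Gaussian waves.

\subsection{Paper layout}
Section~\ref{sec:model} defines the random cavity and pulls the problem back to the box.
Section~\ref{sec:box} shows that the resonant wave vectors of a generic box are
equidistributed and free of additive relations. Different pairs of modes are then coupled
by different Fourier coefficients of the roughness, which leads in Section~\ref{sec:red}
to a random matrix. Section~\ref{sec:rm} studies this matrix.
Section~\ref{sec:law} contains the main theorems, and Section~\ref{sec:concl} describes
their limitations.

\subsection{General notation}
Constants may depend on the fixed data of Section~\ref{sec:model}, but not on the size $L$
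or the proportions $a$ of the box, and $L$ is always large. We write $X\prec Y$ or
$X=O_\prec(Y)$ if, for all $\delta,C>0$ and large $L$, we have $|X|\le L^\delta Y$ with
probability at least $1-L^{-C}$. This notation also covers deterministic $X$. The operator,
trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$, and
$\Im X=(X-X^*)/(2\ii)$. The norm $\|\cdot\|_\Lip$ includes the supremum norm, and
$(\cdot,\cdot)$ is the bilinear $L^2$ pairing. Sign vectors $\sigma$ act componentwise, and
$[q]:=(|q_1|,|q_2|)$ for $q\in\Z^2$. When a wall $\{x_j=0\}$ is under consideration,
$n_\parallel$ is the vector $n\in\N_0^3$ with its $j$th entry removed.

\section{Maxwell's equations on a rough cavity}\label{sec:model}
\subsection{Domain perturbations}
We choose units in which the reference frequency and the speed of light equal one. For
$a\in[1,2]^3$, the nominal domain and its Weyl density of eigenfrequencies are
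\[
\Dn:=\prod_{j=1}^3(0,\pi a_jL),\qquad\varrho:=|\Dn|/\pi^2=\pi a_1a_2a_3L^3 .
\]

\begin{assumption}\label{ass:shape}
Fix $\gamma\le10^{-3}$ with $\gamma\ne0$, and put $\kappa:=L^\gamma$. Fix a compactly supported
Lipschitz function $\varphi:\R^2\to\R$ which is even in each variable and equals one on
$[-5,5]^2$. Let $\by=(y_{j,q})$, $1\le j\le3$, $q\in\N_0^2$, be independent standard Gaussian
variables. For $\{j,k,l\}=\{1,2,3\}$ with $k<l$, let
\[
h_j(x):=\frac1L\sum_{q\in\Z^2}\varphi(q/L)\,y_{j,[q]}
\exp\Big(\frac{\ii q_1x_k}{a_kL}+\frac{\ii q_2x_l}{a_lL}\Big).
\]
The cavity is $\D:=\bT(\Dn)$, where
\[
\bT(x):=x+\frac\kappa L\,\bu(x),\qquad\bu(x):=\sum_{j=1}^3h_j(x)(1-x_j)_+\,\mathbf e_j .
\]
\end{assumption}

Each $h_j$ is real band-limited white noise, with variance and correlation length of order
one. Gaussian tail bounds on a fine grid give $\|\bu\|_{L^\infty}+\|\dd\bu\|_{L^\infty}\prec1$. On
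the negligible event $\|\dd\bT-I\|_{L^\infty}>1/2$ we replace $\bT$ by the identity, so that $\bT$ is
always bi-Lipschitz.

\subsection{Lossy cavity problem}
Fix $N$ real current profiles in $C_c^\infty(\R^3;\R^3)$ and $N$ points $\hat x_\ell\in(0,1)^3$,
which need not be distinct. Let $\bJ_\ell$ be the $\ell$th profile translated by
$(\pi a_jL\hat x_{\ell,j})_{j=1}^3$.

\begin{problem}\label{prob:cav}
Given $z$ with $\Im z\ge0$, put $w:=1+z/\varrho$. Find $\bE_\ell\in\bm H_0(\curl;\D)$ with
\[
\curl\curl\bE_\ell-w^2\bE_\ell=w\bJ_\ell\quad\text{in }\D,
\]
and evaluate $\cG_{\ell\ell'}(z):=\int_\D\bJ_\ell\cdot\bE_{\ell'}$.
\end{problem}

Up to normalization and the sign convention for time, this is the cavity problem of
\cite{AJSZ22} with permeability one and permittivity $w^2$. The impedance matrix is
$-\ii\cG$. Near $w=1$ the problem is uniquely solvable unless $w$ is one of the
eigenfrequencies $\omega_i>0$ of $\D$. With real orthonormal modes $\bE^{(i)}$, we set
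\[
\Xi_L:=\sum_i\delta_{\varrho(\omega_i-1)},\qquad
\bv_i:=\sqrt{\pi\varrho/2}\,\Big(\int_\D\bJ_\ell\cdot\bE^{(i)}\Big)_{\ell=1}^N .
\]

\begin{definition}\label{def:rcm}
If $\hat x_\ell=\hat x_{\ell'}$, let $\cG^{\rm rad}_{\ell\ell'}$ be the limit of
$w(\bJ_\ell,(\curl\curl-w^2)^{-1}\bJ_{\ell'})$ as $w\to1+\ii0$, with the resolvent taken in
$\R^3$. Otherwise let $\cG^{\rm rad}_{\ell\ell'}:=0$. Let $\Xi=\sum_i\delta_{\xi_i}$ be the
$\mathrm{Sine}_1$ process, that is, the bulk limit of the GOE, with intensity one. Let
$\bg_i$ be independent centred Gaussian vectors with covariance $\Im\cG^{\rm rad}$,
independent of $\Xi$. Then $\cG^{\rm RCM}$ is defined by \eqref{eq:rcm}.
\end{definition}

The process $\Xi$ is simple and stationary, and its two-point cluster function is
integrable \cite{Mehta}. Hence
\begin{equation}\label{eq:var}
\operatorname{Var}\sum_if(\xi_i)\lesssim\|f\|_{L^2}^2 .
\end{equation}
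It follows that \eqref{eq:rcm} converges in probability. The limit is meromorphic in $z$,
since the series for $\cG^{\rm RCM}(z)-\cG^{\rm RCM}(\ii)$ converges absolutely.

\subsection{Pullback to the nominal domain}
The operator $\cA(\bE,\bH):=(\curl\bH,\curl\bE)$ with domain
$\bm H_0(\curl;\Dn)\times\bm H(\curl;\Dn)$ is real and self-adjoint. The covariant pullback
\cite[Lemma~2.2]{JSZ} turns the first order form of Problem~\ref{prob:cav} into
$(\cA-w\varepsilon_\bT)\Psi=(\bJ_\ell,0)$. Here
$\varepsilon_\bT=\det(\dd\bT)\,\dd\bT^{-1}\dd\bT^{-\top}$ acts on both fields, and we used that
$\bT$ is the identity near the antennas. With
\[
\sH:=\varrho(\cA-1),\qquad\sV:=\varrho(I-\varepsilon_\bT),\qquad\sJ_\ell:=\sqrt\varrho\,(\bJ_\ell,0),
\]
we obtain
\begin{equation}\label{eq:G}
\cG_{\ell\ell'}(z)=\big(\sJ_\ell,(\sH-z+w\sV)^{-1}\sJ_{\ell'}\big).
\end{equation}
We write $\cG^0(z)$ for the same expression with $\sV=0$. The part of $\sV$ which is linear in
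$\by$ is $\sV_1:=\varrho\kappa L^{-1}(\dd\bu+\dd\bu^\top-(\dv\bu)I)$. If $\chi$ is the indicator of the
layer $\{\min_jx_j\le1\}$, then pointwise
\begin{equation}\label{eq:ptw}
|\sV_1|\prec\kappa L^2\chi,\qquad|\sV-\sV_1|\prec\kappa^2L\chi .
\end{equation}

For $n\in\N_0^3$ let $p_n:=(n_j/(a_jL))_j$. For $v=(e,b)\in\R^6$ let
\[
\Phi_n[v]:=\sqrt{8/|\Dn|}\;\big(e_1c_1s_2s_3,\,e_2s_1c_2s_3,\,e_3s_1s_2c_3;\;
b_1s_1c_2c_3,\,b_2c_1s_2c_3,\,b_3c_1c_2s_3\big),
\]
where $c_j=\cos(p_{n,j}x_j)$ and $s_j=\sin(p_{n,j}x_j)$. The ranges of the $\Phi_n$, which we call
\emph{blocks}, decompose $L^2(\Dn;\R^6)$ orthogonally. If $n\in\N^3$, then $\Phi_n$ is an isometry.
For other $n$ we make it one by dropping the vanishing components and adjusting the constant.

One has $\cA\Phi_n[e,b]=\Phi_n[-p_n\times b,p_n\times e]$, so the eigenvalues of $\cA$ on a block
lie in $\{0,\pm|p_n|\}$. For $n\in\N^3$ the eigenvalue $|p_n|$ is double, with eigenprojection
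$\Pi(p_n)$, where
\begin{equation}\label{eq:Pi}
\Pi(p):=\frac12\begin{pmatrix}I-\theta\theta^\top&-\theta\times\\ \theta\times&I-\theta\theta^\top\end{pmatrix},
\qquad\theta=p/|p| .
\end{equation}
The component of $\sJ_\ell$ in any block is $O(1)$. For $n\in\N^3$, expanding $c_j$ and $s_j$ in
exponentials shows that its component in this eigenspace is
\begin{equation}\label{eq:j}
\bj_\ell(n)=\Pi(p_n)\sum_{\sigma\in\{\pm1\}^3}e^{\ii\pi n\cdot\sigma\hat x_\ell}F_{\ell,\sigma}(p_n),
\end{equation}
with fixed smooth functions $F_{\ell,\sigma}$. Let $\mathcal B\subset\R^3$ be the finite set consisting
of $0$ and all $\sigma\hat x_\ell+\sigma'\hat x_{\ell'}$.

\section{The spectrum of a generic box}\label{sec:box}
Put
\[
\Gamma:=\kappa^2,\qquad K:=L^{1/50},\qquad d_n:=\varrho(|p_n|-1),\qquad\cN:=\{n\in\N_0^3:|d_n|\le K\}.
\]
The roughness will mix about $\Gamma$ modes, and the \emph{window} $\cN$ is much wider than this.
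A statement holds for \emph{most} $a$ if the measure of the exceptional set tends to zero as
$L\to\infty$. We use the coordinates $t=(a_j^{-2})_j\in[\frac14,1]^3$, in which $|p_n|^2=\nu_n\cdot t$ with
$\nu_n:=(n_j^2/L^2)_j$.

\subsection{Counting and equidistribution}
\begin{lemma}\label{lem:count}
For most $a$, uniformly in $1\le R\le K$, and with all sums restricted to $|p_n|\le2$,
\begin{equation}\label{eq:count}
\sum_n\frac1{1+|d_n|}\prec1,\qquad\sum_n\frac1{R^2+d_n^2}\prec\frac1R,\qquad
\sum_{n\notin\N^3}\frac1{1+|d_n|}\le L^{-1/2}.
\end{equation}
In particular $\cN\subset\N^3$. Moreover, for each wall,
\begin{equation}\label{eq:line}
\sum_{n:\,n_\parallel=q}\frac1{R+|d_n|}\lesssim\frac1R\qquad\text{for all }q\in\N_0^2 .
\end{equation}
\end{lemma}
\begin{proof}
Only $O(L^3)$ indices can satisfy $|p_n|\le2$, and $O(L^2)$ of them lie outside $\N^3$. For each
of them and each $R\geq1$, the set of $t$ with $|d_n|\le R$ has measure $O(R/L^3)$. Markov's
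inequality, with a union bound over dyadic $R$, gives \eqref{eq:count}. The sum in
\eqref{eq:line} has $O(L)$ terms, and their values $d_n$ are at least $cL$ apart. It is therefore
$O(1/R+L^{-1}\log L)$.
\end{proof}

For $\beta\in\mathcal B$ and a Lipschitz function $F$ supported in $\{\frac12\le|p|\le2\}$, let
\[
\cZ_{\beta,F}(\zeta):=\sum_{n\in\N_0^3}\frac{e^{\ii\pi n\cdot\beta}F(p_n)}{d_n-\zeta},\qquad
\Omega:=\{\Im\zeta\ge\Gamma/2,\ |\zeta|\le\Gamma^{1.02}\},\qquad\zeta_*:=\ii\varrho L^{-1/2}.
\]

\begin{lemma}\label{lem:equi}
Let $\gamma>0$. For most $a$, and for all such $\beta$, $F$ and all $\zeta\in\Omega$,
\[
|\cZ_{\beta,F}(\zeta)-\cZ_{\beta,F}(\zeta_*)|\lesssim\Gamma^{-1/20}\|F\|_\Lip .
\]
\end{lemma}
\begin{proof}
Let $|c_n|\le1$ be independent of $t$ and supported in $\{n\in[0,4L]^3:|n|\ge L/2\}$. Put
$f(s):=L^{-3}\sum_nc_n(\nu_n\cdot t-s)^{-1}$ and $s_*:=(1+\ii L^{-1/2})^2$. We first show that
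\begin{equation}\label{eq:L1}
\int|f(s)-f(s_*)|\,\dd t\lesssim\Gamma^{-1/2}\qquad\text{if }\Im s\gtrsim\Gamma L^{-3},\ |s-1|\le1/L .
\end{equation}
Indices with an entry below $L^{7/8}$ contribute $O(L^{-1/8}\log L)$, and we discard them. Write
\[
f(s)-f(s_*)=\ii L^{-3}\int_0^\infty(e^{\ii\tau s}-e^{\ii\tau s_*})\sum_nc_ne^{-\ii\tau\nu_n\cdot t}\,\dd\tau .
\]
The bracket is $O(\psi(\tau))$ with $\psi(\tau):=\min(\tau L^{-1/2},e^{-\tau\Im s})$. The range $\tau\le1$
contributes $O(L^{-1/2})$.

Let $f_T$ be the contribution of $[T,2T]$. Integrate $|f_T|^2$ against a nonnegative majorant of
the cube of parameters whose Fourier transform is supported in the unit ball. A pair $(n,m)$
contributes only if $|\tau\nu_n-\tau'\nu_m|\le1$ for some $\tau,\tau'\in[T,2T]$, and then it
contributes $O(L^{-6}\psi(T)^2T)$. For such a pair $|n-\sqrt{\tau'/\tau}\,m|\lesssim L^{9/8}/T$, so
all $|n_km_l-n_lm_k|$ are $O(Y)$ with $Y:=L^{17/8}/T$. We may assume $n_1\ge L/4$. Given $n_1$ and
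$m_1$, each of the pairs $(n_2,m_2)$ and $(n_3,m_3)$ has $O(\gcd(n_1,m_1)+Y)$ possible values.
So there are $O(L^3+L^2Y^2)$ contributing pairs, and
\[
\|f_T\|_{L^2(\dd t)}\lesssim\psi(T)\big(T^{1/2}L^{-3/2}+L^{1/8}T^{-1/2}\big).
\]
The sum over dyadic $T$ is $O(\Gamma^{-1/2}+L^{-1/8})$, which proves \eqref{eq:L1}.

For $\zeta\in\Omega$ and $w=1+\zeta/\varrho$, the point $s=w^2$ lies in the region
$\Im s\ge c\Gamma L^{-3}$, $|s-1|\le C\Gamma^{1.02}L^{-3}$. By Cauchy's formula we may insert a
supremum over this region inside \eqref{eq:L1}, at the cost of a factor $O(\Gamma^{0.02})$. Divide
$[0,4L]^3$ into $O(\Gamma^{0.3})$ cubes of side about $\Gamma^{-0.1}L$, and take $c_n=e^{\ii\pi n\cdot\beta}$
on one cube at a time. The sum of the resulting suprema has integral $O(\Gamma^{-0.18})$. It is
thus at most $\Gamma^{-0.1}$ for most $a$.

By \eqref{eq:count}, $\sum_{n\in[0,4L]^3}|d_n-\zeta|^{-1}\prec\Gamma^{0.02}$ on $\Omega\cup\{\zeta_*\}$.
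Replacing $F$ by a constant on each cube therefore costs $O_\prec(\Gamma^{-0.08})\|F\|_\Lip$. We
conclude with the identity $(|p|-w)^{-1}=2w(|p|^2-w^2)^{-1}+(|p|+w)^{-1}$, noting that $w$ varies
by $O(L^{-1/2})$.
\end{proof}

By \eqref{eq:count}, the terms with $n\notin\cN$ change $\cZ_{\beta,F}$ by
$O_\prec(\Gamma^{1.02}/K)\|F\|_\Lip$ between any two points of $\Omega\cup\{0\}$. Hence
\begin{equation}\label{eq:E1}
\sum_{n\in\cN}e^{\ii\pi n\cdot\beta}F(p_n)\Big(\frac1{d_n-\zeta}-\frac1{d_n-\ii\Gamma}\Big)
=O(\Gamma^{-1/20})\|F\|_\Lip,\qquad\zeta\in\Omega .
\end{equation}
For real $F$ with $\|F\|_\Lip\lesssim1$, the quantity $\Im\cZ_{0,F}(\zeta_*)$ is a Riemann sum of mesh
$O(1/L)$ for a Poisson kernel of width $L^{-1/2}$. With $\mathbb S^2_+$ the positive octant of the
unit sphere, this gives
\begin{equation}\label{eq:E2}
\sum_{n\in\cN}F(p_n)\frac R{d_n^2+R^2}=\int_{\mathbb S^2_+}F\,\dd\theta+o(1),\qquad\Gamma\le R\le\Gamma^{1.02}.
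\end{equation}
Only the values of $F$ near the unit sphere matter in \eqref{eq:E1} and \eqref{eq:E2}.

\subsection{Absence of additive relations}
\begin{lemma}\label{lem:sidon}
For most $a$, distinct elements of $\cN$ differ in every entry, and the following holds for each
wall. If $n,m,n',m'\in\cN$, $n\ne m$, and
\begin{equation}\label{eq:coll}
[n_\parallel+\sigma m_\parallel]=[n'_\parallel+\sigma'm'_\parallel],
\end{equation}
then $\{n,m\}=\{n',m'\}$ and $\sigma=\sigma'$.
\end{lemma}
\begin{proof}
Membership in $\cN$ implies $n\in[0,3L]^3$ and $|\nu_n\cdot t-1|\le r:=K/L^3$. We assume $\cN\subset\N^3$
and put $\epsilon:=K^{-5}$.

\emph{Step 1: pairs.} Call $n\ne m$ a bad pair if, for some $k\ne l$,
\[
|n_k-m_k|\le\epsilon L,\qquad\text{or}\quad m_k=3n_k,\qquad\text{or}\quad|n_km_l-n_lm_k|\le\epsilon L^2 .
\]
There are $O_\prec(\epsilon L^6)$ bad pairs. If $n,m\in\cN$ for some $t$, then $\nu_n-\nu_m$, whose length
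is at least $L^{-2}\gg r$, is almost orthogonal to $t$, whereas $\nu_n\cdot t\approx1$. So the two
vectors are uniformly transversal, and the set of such $t$ has measure $O(r^2/|\nu_n-\nu_m|)$.

By the divisor bound, $O_\prec(X(L+X)^2)$ pairs satisfy $0<\max_k|n_k^2-m_k^2|\le X$. Thus
$\sum_{n\ne m}|\nu_n-\nu_m|^{-2}\prec L^6$. By Cauchy--Schwarz, $\cN$ contains a bad pair only on a set
of measure $O_\prec(K^2\epsilon^{1/2})=o(1)$. We exclude this set. This proves the first assertion.

If $\{n,m\}=\{n',m'\}$, then \eqref{eq:coll} forces $\sigma=\sigma'$, because all entries are positive.
So let \eqref{eq:coll} hold for two different pairs and, say, for the wall $\{x_3=0\}$. After sign
changes, the four tangential parts become points $x^1,\dots,x^4\in\Z^2$ with sum zero. At least
three of $n,m,n',m'$ are distinct, since $n'=m'=n$ would give $m_1\in\{n_1,3n_1\}$. Below, products of
vectors are componentwise. The \emph{area} of three indices is the area of the triangle formed by the
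squares $xx$ of their tangential parts.

\emph{Step 2: some triple has area $\gtrsim\epsilon^3L^4$.} Suppose that exactly three indices are
distinct, and let $x$ be the tangential part of the repeated one. Its two copies cannot cancel in
either coordinate. So, up to signs, the other two points are $x\pm v$, with $|v_k|\ge\epsilon L$ and
$|\det(x,v)|\ge\epsilon L^2$. The area is $2|v_1v_2\det(x,v)|$.

If all four indices are distinct, define $u,v,w$ by $2u=x^1+x^2$, $2v=x^1+x^3$ and $2w=x^1+x^4$.
All their entries have modulus at least $\epsilon L/2$. We have $8vw=x^1x^1+x^2x^2-x^3x^3-x^4x^4$, and
similarly for $uw$ and $uv$. Hence the determinants
\[
\det(uw,vw)=w_1w_2\det(u,v),\qquad\det(uv,vw)=v_1v_2\det(u,w)
\]
are bounded by a multiple of the largest area. The claim follows from
$2|\det(u,v)+\det(u,w)|=|\det(x^1,x^2)|\ge\epsilon L^2$.

If such a triple lies in $\cN$ for some $t$, a column operation shows that its three vectors $\nu$
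have determinant of modulus $\gtrsim\epsilon^3$. So the triple lies in $\cN$ only for a set of $t$ of measure
$O(r^3\epsilon^{-3})$.

\emph{Step 3: counting.} There are $O(L^7)$ configurations with three distinct indices, and
$L^7r^3\epsilon^{-3}=o(1)$. For four distinct indices there are $O(L^6)$ choices of the $x^i$, and we
must count the normal entries $s_1,\dots,s_4$. Choose real $\lambda_i$ with $\sum\lambda_i=0$ and
$\sum\lambda_ix^ix^i=0$, labelled so that $1=|\lambda_1|\ge\dots\ge|\lambda_4|$. Then $|\lambda_2|\ge1/3$.
Also $|\lambda_3|\gtrsim\epsilon^2$, because $|(x^1_1)^2-(x^2_1)^2|\ge\epsilon^2L^2$. If the four indices lie
in $\cN$ for some $t$, then $|\sum\lambda_is_i^2|\le16rL^2\le1$.

Let $S(\tau):=\sum_{0\le s\le3L}e^{2\pi\ii\tau s^2}$. Then $\int_0^1|S|^2\lesssim L$ and, by the divisor
bound, $\int_0^1|S|^4\prec L^2$. A Fej\'er majorant and H\"older's inequality with exponents
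$2,4,4,\infty$ bound the number of solutions by
\[
C\int_{-1}^1\prod_{i=1}^4|S(\lambda_i\tau)|\,\dd\tau\prec L^{1/2}\cdot L^{1/2}\cdot(L^2\epsilon^{-2})^{1/4}\cdot L .
\]
The excluded measure is therefore $O_\prec(L^{17/2}r^3\epsilon^{-7/2})=O_\prec(K^{41/2}L^{-1/2})=o(1)$.
\end{proof}

Let $\mathfrak A_L\subset[1,2]^3$ be the set where these lemmas hold, with Lemma~\ref{lem:equi}
omitted if $\gamma<0$. Its measure tends to one. From now on $a\in\mathfrak A_L$.

\section{Reduction to a random matrix}\label{sec:red}
\subsection{Weighted estimates}
Let $\sQ$ be the spectral projection of $\sH$ onto $[-K,K]$. We identify its range with
$\bigoplus_{n\in\cN}\operatorname{ran}\Pi(p_n)$. A real unit vector in one of these summands is called a
\emph{window mode}. Put $\sW_R:=(|\sH|+R)^{-1/2}$.

Integrating first in the tangential variables, we find that the blocks of $\sV_1$ have the form
\begin{equation}\label{eq:blocks}
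(\sV_1)_{mn}=\kappa\sum_{j=1}^3\sum_{\sigma\in\{\pm1\}^2}y_{j,[m_\parallel+\sigma n_\parallel]}\;b_{j,\sigma,m,n}.
\end{equation}
Each entry of $b_{j,\sigma,m,n}$ is a bounded multiple of a product of three factors. These are
$\varphi((m_\parallel+\sigma n_\parallel)/L)$, a polynomial of degree at most one in the same argument, and
the integral over $0<x_j<1$ of $1$ or $1-x_j$ against two trigonometric functions with
frequencies $p_{m,j}$ and $p_{n,j}$. So for $|p_n|\le2$,
\begin{equation}\label{eq:b}
\|b_{j,\sigma,m,n}\|\lesssim(1+p_{m,j})^{-1}\,\mathbf 1(|m_\parallel|\le CL).
\end{equation}
For $n\in\N^3$ it is a function of $p_n$ whose Lipschitz norm on $\{|p|\le2\}$ obeys the same bound.

\begin{lemma}\label{lem:weights}
For $1\le R\le K$,
\[
\|\sW_R\sV_1\sW_R\|\prec\kappa R^{-1/2},\qquad\|\sW_R(\sV-\sV_1)\sW_R\|\prec\kappa^2/R,\qquad\|\sW_R\sJ_\ell\|\prec1 .
\]
For a window mode $\Psi$, the linear map $\sB_\Psi:\by\mapsto\sW_K\sV_1\Psi$ satisfies
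$\|\sB_\Psi\|\lesssim\kappa K^{-1/2}$ and $\|\sB_\Psi\|_2\prec\kappa$.
\end{lemma}
\begin{proof}
Let $\sQ_1$ be the projection onto the blocks with $|p_n|\le2$. On such a block
$\|\sW_R\|\le\mathsf w_n:=(|d_n|+R)^{-1/2}$, and $\|\sW_R\sQ_1^\perp\|\le\varrho^{-1/2}$. The third bound thus
follows from \eqref{eq:count}.

Blocks with different $n_\parallel$ remain orthogonal on the layer $\{x_j\le1\}$, and a unit vector of a
block has norm $O(L^{-1/2})$ there. Cauchy--Schwarz and \eqref{eq:line} give
\begin{equation}\label{eq:layer}
\|\chi\sW_R\|\lesssim(LR)^{-1/2}.
\end{equation}
With \eqref{eq:ptw}, this proves the second bound and also $\|\sW_R\sV_1\sW_R\sQ_1^\perp\|\prec\kappa R^{-1/2}$.

Write $\sQ_1\sW_R\sV_1\sW_R\sQ_1=\sum y_{j,q}A_{j,q}$. In \eqref{eq:blocks}, for given $j$ and $m$, each $q$
corresponds to at most four $n_\parallel$ and conversely. Hence, by \eqref{eq:count} and \eqref{eq:line},
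\[
\sum_q\|A_{j,q}f\|^2\lesssim\kappa^2\sum_m\mathsf w_m^2\sum_{n_\parallel}\Big(\sum_{n_j}\mathsf w_n|f_n|\Big)^2
\prec\frac{\kappa^2}R\|f\|^2 .
\]
For symmetric $d\times d$ matrices, a Gaussian series satisfies
$\mathbb P(\|\sum y_kA_k\|\ge s)\le2d\exp(-s^2/(2\|\sum A_k^2\|))$ \cite[Thm.~1.2]{Tropp}. Here $d=O(L^3)$,
and the first bound follows.

Finally, $\|\Psi\|_{L^\infty}\lesssim L^{-3/2}$ and $\|\dd\bu\|_{L^2}\lesssim|\by|$. So $\|\sV_1\Psi\|\lesssim\kappa L^{1/2}|\by|$, and
\eqref{eq:layer} bounds $\|\sB_\Psi\|$. For the last bound, use $\|\sB_\Psi\|_2^2=\E\|\sB_\Psi\by\|^2$ and
$\|\sB_\Psi\by\|\le\sqrt{2K}\,\|\sW_K\sV_1\sW_K\|$.
\end{proof}

\subsection{The effective matrix}
From here until Theorem~\ref{thm:below} we assume $\gamma>0$. Put $\sR_0:=\sQ^\perp\sH^{-1}$,
$\bj_\ell:=\sQ\sJ_\ell$ and $\cG^{\rm far}_{\ell\ell'}:=(\sJ_\ell,\sR_0\sJ_{\ell'})\in\R$.

\begin{proposition}\label{prop:eff}
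Uniformly for $z$ in a bounded set, the Schur complement of $\sH-z+w\sV$ on $\operatorname{ran}\sQ$ exists
with overwhelming probability and has the form $H-z+\cE(z)$. Away from the spectrum,
\begin{equation}\label{eq:schur}
\cG_{\ell\ell'}(z)=\cG^{\rm far}_{\ell\ell'}+\tilde\bj_\ell^\top(H-z+\cE(z))^{-1}\tilde\bj_{\ell'}+O_\prec(\kappa K^{-1/2}).
\end{equation}
All blocks of $\cE(z)$ and of $\tilde\bj_\ell-\bj_\ell$ are $O_\prec(\kappa^3K^{-1/2})$. The real symmetric matrix
$H=D+V$ has the following structure.
\begin{enumerate}
\item There are constants $c_\alpha\in[4,23]$ such that $V_{nn}=0$ and, for $n\ne m$,
\[
V_{nm}=\kappa\sum_{\alpha=1}^6g^\alpha_{nm}\,u_\alpha(n)u_\alpha(m)^\top,\qquad
u_\alpha(n):=\sqrt{c_\alpha}\,\Pi(p_n)\mathbf e_\alpha .
\]
The $g^\alpha_{nm}=g^\alpha_{mn}$ are standard Gaussians, independent apart from this symmetry.
\item $D$ is block diagonal with blocks $d_n+\Sigma(p_n)+\Delta_n$. The function $\Sigma$ is deterministic,
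with $\|\Sigma\|_\Lip\prec\Gamma$ on $\{\frac12\le|p|\le2\}$. The family $(\Delta_n)$ is independent of $V$, and its
entries are centred Gaussians of variance $O(\kappa^2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\|\sW_K^{-1}\sR_0\sW_K^{-1}\|\le2$. By Lemma~\ref{lem:weights} and a Neumann series, the inverse $\sR$
of $\sQ^\perp(\sH-z+w\sV)\sQ^\perp$ exists, and $\|\sW_K^{-1}(\sR-\sR_0)\sW_K^{-1}\|\prec\kappa K^{-1/2}$. The Schur
complement is $\sQ(\sH-z+w\sV-w^2\sV\sR\sV)\sQ$, and \eqref{eq:schur} holds with
$\tilde\bj_\ell=\bj_\ell-w\sQ\sV\sR\sJ_\ell$.

Let $\Psi,\Psi'$ be window modes with indices $n,n'$. Lemma~\ref{lem:weights} gives
\begin{align*}
(\Psi,\sV\sR\sV\Psi')&=(\Psi,\sV_1\sR_0\sV_1\Psi')+O_\prec(\kappa^3K^{-1/2}),\\
(\Psi,\sV\sR\sJ_\ell)&=(\Psi,\sV_1\sR_0\sJ_\ell)+O_\prec(\kappa^2K^{-1/2}).
\end{align*}
The last main term is Gaussian, with standard deviation at most
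$2\|\sB_\Psi\|\|\sW_K\sJ_\ell\|\prec\kappa K^{-1/2}$. This settles $\tilde\bj_\ell$. The factors $w=1+O(L^{-3})$ are
harmless, and three terms remain.

\emph{Step 1: the linear term.} Write $\Psi=(\bE,\bH)=\Phi_n[e,b]$, and likewise for $\Psi'$. The stress tensor
\[
\Theta:=\bE\otimes\bE'+\bE'\otimes\bE+\bH\otimes\bH'+\bH'\otimes\bH-(\bE\cdot\bE'+\bH\cdot\bH')I
\]
has divergence $(|p_n|-|p_{n'}|)(\bH\times\bE'+\bE\times\bH')$. On the walls $\bE$ is normal and $\bH$ is
tangential. Integration by parts yields Hadamard's formula
\begin{equation}\label{eq:had}
(\Psi,\sV_1\Psi')=\frac{\varrho\kappa}L\int_{\Dn}\dd\bu:\Theta
=\frac{\varrho\kappa}L\sum_j\int_{x_j=0}h_j\,(\bH\cdot\bH'-\bE\cdot\bE')+O_\prec(\kappa K/L).
\end{equation}
The wall integrals define $V_{nn'}$ for $n\ne n'$, and $\Delta_n$ for $n=n'$.

Let $n\ne n'$. On $\{x_3=0\}$ the bracket equals $8/|\Dn|$ times
\[
b_1b_1'\,s_1s_1'c_2c_2'+b_2b_2'\,c_1c_1's_2s_2'-e_3e_3'\,s_1s_1's_2s_2' .
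\]
The integral of $h_3$ against each of these three products is $\pi^2a_1a_2L/4$ times a signed sum of the four
variables $y_{3,[n_\parallel+\sigma n'_\parallel]}$. Here we used $\varphi=1$ on $[-5,5]^2$. The three sign patterns
are orthogonal. This wall thus contributes $4a_1a_2\kappa(g\,b_1b_1'+g'b_2b_2'+g''e_3e_3')$, with independent
standard Gaussians $g,g',g''$. Adding the other two walls gives the formula in (1). The independence
assertions follow from Lemma~\ref{lem:sidon}.

\emph{Step 2: the term $(\Psi,\sV_1\sR_0\sV_1\Psi')$.} This is a quadratic form in $\by$ with matrix
$\sB_\Psi^\top\sW_K^{-1}\sR_0\sW_K^{-1}\sB_{\Psi'}$. The Hilbert--Schmidt norm of this matrix is
$O_\prec(\kappa^2K^{-1/2})$. By hypercontractivity, so is the deviation of the form from its mean, which is the trace.

By \eqref{eq:blocks}, an index $(j,q)$ contributes to the trace only if
$[q+\sigma n_\parallel]=[q+\sigma'n'_\parallel]$ for some $\sigma,\sigma'$. If $n\ne n'$, then $n$ and $n'$ differ in every entry,
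and this leaves $O(1)$ indices. The mean is then $O(\kappa^2/K)$.

If $n=n'$, the mean is given by $\sum_m\E\,(\sV_1)_{mn}^\top(\sR_0)_{mm}(\sV_1)_{mn}$. Since $n\in\N^3$, whether
$[m_\parallel+\sigma n_\parallel]=[m_\parallel+\sigma'n_\parallel]$ does not depend on $n$. The sum is therefore a function of $p_n$.
By \eqref{eq:b} and \eqref{eq:count}, its Lipschitz norm is at most
\[
C\kappa^2\sum_j\sum_{|m_\parallel|\le CL}\|(\sR_0)_{mm}\|\,(1+p_{m,j})^{-2}\prec\kappa^2 .
\]
We include it, with a minus sign, in $\Sigma$.

\emph{Step 3: the term $(\Psi,(\sV-\sV_1)\Psi')$.} Recall that $|\Psi||\Psi'|\lesssim L^{-3}$. The cubic Taylor remainder of
$\sV$ contributes $O_\prec(\kappa^3/L)$. Products involving two walls are supported in a set of volume $O(L)$ and
contribute $O_\prec(\kappa^2/L)$. The rest is a sum over $j$ of terms $\varrho\kappa^2L^{-2}f\tilde\chi(x_j)$. Here $f$ is a product of
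two factors taken from $h_j$ and its first derivatives, and $\tilde\chi$ is bounded and supported in $[0,1]$.

The integrand is even in the tangential variables, so we may average it over a full period. The result is $\kappa^2$
times a bounded combination of the Fourier coefficients $\hat f(\sigma n_\parallel+\sigma'n'_\parallel)$. These have the form
\[
\hat f(q)=L^{-2}\sum_{|q'|\le CL}O(1)\,y_{j,[q']}\,y_{j,[q-q']},
\]
with deterministic coefficients. Each variable occurs in $O(1)$ terms, so $\hat f(q)-\E\hat f(q)\prec1/L$. If $q\ne0$, only
$O(L)$ terms have nonzero mean. Hence only $\E\hat f(0)=O(1)$ survives. It occurs only when $n_\parallel=n'_\parallel$,
that is, when $n=n'$. It then contributes $\kappa^2$ times a function of $p_n$ of bounded Lipschitz norm, which we
include in $\Sigma$.
\end{proof}

\section{Analysis of the effective matrix}\label{sec:rm}
We condition on $(\Delta_n)$ and assume $\max_n\|\Delta_n\|\le\kappa\log L$, which holds with overwhelming
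probability. All estimates are uniform in this conditioning, and $D$ now counts as deterministic. Let
$G(z):=(H-z)^{-1}$. Let $\lambda_i$ and $\psi_i$ be the eigenvalues and real orthonormal eigenvectors of $H$.

Let $P_\alpha$ be block diagonal with blocks $u_\alpha(n)u_\alpha(n)^\top$, so that $4\le\sum_\alpha P_\alpha\le23$. For deterministic
$X$ and $Y$ we have $\E VYV=\cS[Y]+\cT[Y]$ and $\E\tr(XV)\tr(YV)=\cC(X,Y)$, where
\begin{align*}
\cS[Y]&:=\Gamma\sum_\alpha P_\alpha\tr(P_\alpha Y),\\
\cT[Y]&:=\Gamma\sum_\alpha\Big(P_\alpha Y^\top P_\alpha-2\sum_n(u^\top Yu)\,uu^\top\Big),\\
\cC(X,Y)&:=\Gamma\sum_\alpha\Big(\tr XP_\alpha(Y+Y^\top)P_\alpha-2\sum_n(u^\top Xu)(u^\top Yu)\Big),
\end{align*}
and $u=u_\alpha(n)$. In particular $\|\cT[Y]\|_2\lesssim\Gamma\|Y\|_2$ and $|\cC(X,Y)|\lesssim\Gamma\|X\|_2\|Y\|_2$.

\subsection{Deterministic approximation}
We call a block diagonal matrix $B$ \emph{regular} if its blocks are compressions of
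$\sum_{\beta\in\mathcal B}e^{\ii\pi n\cdot\beta}F_\beta(p_n)$ with $\|F_\beta\|_\Lip\lesssim1$. For such $B$ put
$\tau(B):=\sum_{n\in\cN}(d_n-\ii\Gamma)^{-1}\tr B_n$. By \eqref{eq:E2} and \eqref{eq:Pi},
\[
\Im\tau(I)=\pi+o(1),\qquad\Im\tau(P_\alpha)=\pi c_\alpha/6+o(1)\ge2 .
\]

\begin{lemma}\label{lem:M}
For $0\le\eta\le\Gamma$ there is a block diagonal solution $M_\eta=M_\eta^\top$ of
\[
M_\eta=(D-\ii\eta-\cS[M_\eta])^{-1}
\]
with $1\le\tr P_\alpha\Im M_\eta\lesssim1$, $\|M_\eta\|\le1/\Gamma$ and $\|M_\eta\|_2^2\lesssim1/\Gamma$. The matrix $M:=M_0$ satisfies
$\|M_\eta-M\|_1\lesssim\eta/\Gamma$ and, for regular $B$,
\begin{equation}\label{eq:Mreg}
|\tr BM-\tau(B)|+\Gamma|\tr BMP_\alpha M|\prec\Gamma^{-1/20}.
\end{equation}
\end{lemma}
\begin{proof}
For $m$ in the polydisc $|m_\alpha-\tau(P_\alpha)|\le1$, let $M(m):=(D-\ii\eta-\Gamma\sum m_\alpha P_\alpha)^{-1}$. Its blocks are
$(d_n+\Delta_n-Z(p_n))^{-1}$, where $\Im Z\ge\Gamma$ and $\|Z\|_\Lip\prec\Gamma$. Here $Z(p)$ is extended by $\ii\Gamma$ on
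$\ker\Pi(p)$. The blocks are $O_\prec((\Gamma+|d_n|)^{-1})$. By \eqref{eq:count}, dropping the $\Delta_n$ changes $\tr BM(m)$ by
$O_\prec(\kappa/\Gamma)$. Next,
\[
(d_n-Z(p_n))^{-1}=\frac1{2\pi\ii}\oint\frac{(\zeta-Z(p_n))^{-1}}{d_n-\zeta}\,\dd\zeta,
\]
along the boundary of the rectangle $|\Re\zeta|\le\Gamma L^\delta$, $\Gamma/2\le\Im\zeta\le\Gamma L^\delta$. For small $\delta>0$ this
contour lies in $\Omega$, and on it $\|(\zeta-Z)^{-1}\|_\Lip\prec1/\Gamma$. After taking the trace against $B$, we use
\eqref{eq:E1} to replace $d_n-\zeta$ by $d_n-\ii\Gamma$. This gives
\[
\tr BM(m)=\tau(B)+O_\prec(\Gamma^{-1/20}).
\]
In particular $\|M(m)\|_2^2\le\Gamma^{-1}\tr\Im M(m)\lesssim1/\Gamma$.

By Cauchy's estimate, $\partial_{m_\alpha}\tr BM(m)=\Gamma\tr BM(m)P_\alpha M(m)$ is $O_\prec(\Gamma^{-1/20})$ on the polydisc of radius $1/2$.
So $m\mapsto(\tr P_\alpha M(m))_\alpha$ is a contraction there, and its fixed point defines $M_\eta$. By the resolvent
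identity, this map differs by $O(\eta/\Gamma)$ from the one for $\eta=0$. The same is then true of the fixed points,
and the resolvent identity bounds $\|M_\eta-M\|_1$.
\end{proof}

Put $\mu_\alpha:=\tr P_\alpha\Im M$, $\fm:=\tr\Im M=\pi+o(1)$ and $\av B:=\fm^{-1}\tr B\Im M$. The equation for $M$ implies
\begin{equation}\label{eq:ward}
\Im M=M\,\cS[\Im M]\,M^*=M^*\cS[\Im M]\,M .
\end{equation}

\begin{lemma}\label{lem:stab}
Let $M_1,M_2\in\{M,M^*\}$, $\|B\|\lesssim1$ and $\av B=0$. Then $A-\cS[M_2AM_1]=B$ has a solution with $\|A\|\prec1$.
\end{lemma}
\begin{proof}
For $A=B+\sum x_\alpha P_\alpha$, it suffices to solve $(I-T)x=f$, where
\[
T_{\alpha\alpha'}=\Gamma\tr P_\alpha M_2P_{\alpha'}M_1,\qquad f_\alpha=\Gamma\tr P_\alpha M_2BM_1=O(1).
\]
If $M_1=M_2$, then $T=o(1)$ by \eqref{eq:Mreg}. Otherwise $T_{\alpha\alpha'}=\Gamma\sum_n|u_\alpha(n)^\top M_{nn}u_{\alpha'}(n)|^2$ is symmetric. By
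\eqref{eq:ward}, $T\mu=\mu$ and $\mu\cdot f=\tr B\Im M=0$. Moreover,
\[
\bar x\cdot(I-T)x=\frac12\sum_{\alpha,\alpha'}T_{\alpha\alpha'}\mu_\alpha\mu_{\alpha'}\Big|\frac{x_\alpha}{\mu_\alpha}-\frac{x_{\alpha'}}{\mu_{\alpha'}}\Big|^2 .
\]
The pairs with $|\alpha-\alpha'|\ne3$ form a connected graph. It is therefore enough to show that
$T_{\alpha\alpha'}\gtrsim L^{-\delta}$ for these pairs and every small $\delta>0$.

For these pairs, the entry $\Pi_{\alpha\alpha'}$ of \eqref{eq:Pi} does not vanish identically on $\mathbb S^2_+$. The equation for $M$ gives
\[
|u_\alpha\cdot u_{\alpha'}|\le|d_n|\,|u_\alpha^\top M_{nn}u_{\alpha'}|+O_\prec(\Gamma)\|M_{nn}\| .
\]
Square this, multiply by $R/(d_n^2+R^2)$ with $R=\Gamma L^\delta$, and sum over $n$. By \eqref{eq:E2},
$1\lesssim L^\delta T_{\alpha\alpha'}+O_\prec(L^{-\delta})$.
\end{proof}

\subsection{Local law}
\begin{proposition}\label{prop:ll}
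For $1\le\eta\le\Gamma$ and deterministic $B$ with $\|B\|\lesssim1$,
\[
\tr B(G(\ii\eta)-M)\prec1/\eta+\eta/\Gamma .
\]
\end{proposition}
\begin{proof}
We use the method of characteristics of \cite{vSW}. First let $\eta\ge L^\delta$. In this proof $\mu_\alpha$ refers to $M_\eta$.
Obtain $V_t$, $0\le t\le1$, by replacing the $g^\alpha_{nm}$ with Brownian motions, and put
\[
G_t:=\big(D+V_t-\ii\eta-(1-t)\cS[M_\eta]\big)^{-1}.
\]
Then $G_0=M_\eta$, and $G_1$ has the law of $G(\ii\eta)$. By It\^o's formula,
\begin{equation}\label{eq:ito}
\dd G_t=-G_t\,\dd V_t\,G_t+G_t\cT[G_t]G_t\,\dd t+G_t\cS[G_t-M_\eta]G_t\,\dd t .
\end{equation}
Let $\vartheta_t:=1-t+c\eta/\Gamma$ with $c>0$ small. The resolvent identity gives
\begin{equation}\label{eq:wardG}
\Im G_t\ge\vartheta_t\,G_t\cS[\Im M_\eta]G_t^*\ge\Gamma\vartheta_t\,G_tG_t^* .
\end{equation}

Stop the process when $\Lambda_t:=\max_\alpha|\tr P_\alpha(G_t-M_\eta)|/\mu_\alpha$ reaches $L^{-\delta/2}$. Until then $\tr\Im G_t\lesssim1$,
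so $\|G_t\|+\|G_t\|_2^2\lesssim(\Gamma\vartheta_t)^{-1}$. Take the trace of \eqref{eq:ito} against $B$. The martingale has quadratic
variation $O(\int_0^t\Gamma(\Gamma\vartheta_s)^{-3}\dd s)=O((\Gamma\vartheta_t)^{-2})$. By the Burkholder--Davis--Gundy inequality on dyadic
ranges of $\vartheta_t$, it is $O_\prec(1/(\Gamma\vartheta_t))$ uniformly in $t$. The term with $\cT$ contributes
$O(\int_0^t\Gamma(\Gamma\vartheta_s)^{-2}\dd s)$, which obeys the same bound.

Since $G_t=G_t^\top$, we have $|\tr P_\alpha G_tP_{\alpha'}G_t|\le\tr P_\alpha G_tP_{\alpha'}G_t^*$. For $B=P_\alpha$, the last drift is thus bounded by
\[
\Lambda_t\tr P_\alpha G_t\cS[\Im M_\eta]G_t^*\le\Lambda_t(1+\Lambda_t)\mu_\alpha/\vartheta_t ,
\]
where we used \eqref{eq:wardG}. Hence
\[
\Lambda_t\le O_\prec\Big(\frac1{\Gamma\vartheta_t}\Big)+(1+L^{-\delta/2})\int_0^t\frac{\Lambda_s}{\vartheta_s}\,\dd s .
\]
The Gronwall factor between times $s$ and $t$ is $O(\vartheta_s/\vartheta_t)$, so $\Lambda_t\prec1/(\Gamma\vartheta_t)\lesssim L^{-\delta}$. With
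overwhelming probability, the process is therefore never stopped. For general $B$ the last drift is
$O(\Gamma\Lambda_t\|G_t\|_2^2)$, whose integral is $O_\prec(1/\eta)$. Lemma~\ref{lem:M} replaces $M_\eta$ by $M$.

For $1\le\eta<L^\delta$ we have $\|G(\ii\eta)-G(\ii L^\delta)\|_1\le L^\delta\tr\Im G(\ii L^\delta)\prec L^\delta$. This suffices, as $\delta$ is arbitrary.
\end{proof}

Taking $B=I$, we obtain for $1\le R\le\Gamma$
\begin{equation}\label{eq:dos}
\#\{i:|\lambda_i|\le R\}\prec R,\qquad\sum_{|\lambda_i|>R}\lambda_i^{-2}\prec1/R .
\end{equation}
In particular, $\|G(z)\|_2\prec1$ and $\tr B(G(z)-M)\prec1$ on compact subsets of $\C\setminus\R$. All resolvent
expressions below are bounded by a fixed power of $L$, so bounds of type $\prec$ may be used inside expectations.

\subsection{Equidistribution of eigenvectors}
Let $E_R$ be the spectral projection of $H$ onto $[-R,R]$.

\begin{proposition}\label{prop:eth}
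Let $\eta:=\Gamma^{1/4}$. For deterministic $B$ with $\|B\|\lesssim1$,
\[
\E\|E_\eta(B-\av B)E_\eta\|_2^2\prec\Gamma^{-1/8}.
\]
\end{proposition}
\begin{proof}
We may assume $\av B=0$. For $k=1,2$ let $(z_k,M_k)$ be $(\ii\eta,M)$ or $(-\ii\eta,M^*)$. Put $G_k:=G(z_k)$ and
$X:=G_1BG_2$. The number $\Upsilon:=\|X\|_2$ is the same for all four choices. We split
$X=E_RX+E_R^\perp XE_R+E_R^\perp XE_R^\perp$ with $R=\eta^{3/2}$. By \eqref{eq:dos}, the first two parts have rank $O_\prec(R)$, and
\begin{equation}\label{eq:X1}
\|X\|_1\prec\eta^{3/4}\Upsilon+\eta^{-3/2}.
\end{equation}

By Lemma~\ref{lem:stab}, choose $A$ with $A-\cS[M_2AM_1]=B^*$ and $\|A\|\prec1$. Insert
\begin{equation}\label{eq:exp}
G_1=M_1-M_1(V+\cS[M_1]-z_1)G_1
\end{equation}
into $\E\tr AX$, and integrate by parts in $V$. Since $\tr AM_1\cS[X]M_2=\tr\cS[M_2AM_1]X$, we get
\[
\E\tr B^*X=\E\tr AM_1\Big(BG_2+z_1X+\cS[G_1-M_1]X+\cS[X](G_2-M_2)+\cT[G_1]X+\cT[X]G_2\Big).
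\]
We have $\|G_k\|_2\prec\eta^{-1/2}$. So the first term is $O_\prec((\Gamma\eta)^{-1/2})=O_\prec(\eta^{-5/2})$, and the last two are
$O_\prec(\eta^{-1/2}\Upsilon)$. The other three are $O_\prec(\|X\|_1/\eta)$. This is immediate for $z_1X$, and for the other two it
follows from Proposition~\ref{prop:ll} applied to $P_\alpha$ and to $\Gamma AM_1P_\alpha$.

Now $\eta^2\Upsilon^2=\tr B^*\Im G(\ii\eta)B\Im G(\ii\eta)$ is a linear combination of the four traces $\tr B^*X$. With
\eqref{eq:X1}, this gives
\[
\eta^2\,\E\Upsilon^2\prec\eta^{-5/2}+\eta^{-1/4}(\E\Upsilon^2)^{1/2}.
\]
Hence $\E\Upsilon^2\prec\eta^{-9/2}$. Finally, $\|E_\eta BE_\eta\|_2^2\le4\eta^4\Upsilon^2$.
\end{proof}

We write $X\simeq Y$ if $\E|X-Y|\le L^{-c}$ for some $c>0$. This relation is preserved under multiplication by
resolvent expressions which are $O_\prec(1)$.

\begin{corollary}\label{cor:micro}
Let $k\ge2$. Uniformly for deterministic matrices of norm $O(1)$, and for spectral parameters in a compact subset of $\C\setminus\R$,
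\begin{gather}
\tr B_1G(z_1)\cdots B_kG(z_k)\simeq\av{B_1}\cdots\av{B_k}\tr G(z_1)\cdots G(z_k),\label{eq:m1}\\
\tr B(G(z)-M)\simeq\av B\tr(G(z)-M),\label{eq:m2}\\
\textstyle\sum_n\|G_{nn}(z)\|_2^2\simeq0 .\label{eq:m3}
\end{gather}
\end{corollary}
\begin{proof}
Let $\eta=\Gamma^{1/4}$. By \eqref{eq:dos}, $\|G(z)E_\eta^\perp\|_2\prec\eta^{-1/2}$. So in \eqref{eq:m1} we may replace each $G$ by
$E_\eta GE_\eta$ and apply Proposition~\ref{prop:eth}.

For \eqref{eq:m2}, assume $\av B=0$ and put $\eta_0:=\Gamma^{1/8}$. Proposition~\ref{prop:ll} settles the point $\ii\eta_0$. By the
resolvent identity,
\[
|\tr B(G(z)-G(\ii\eta_0))|\lesssim\|E_\eta BE_\eta\|_2\|G(z)\|_2+\eta_0\sum_{|\lambda_i|>\eta}\lambda_i^{-2}\simeq0 .
\]

For \eqref{eq:m3}, let $B$ be block diagonal with independent uniform entries $\pm1$, in orthonormal bases of the
blocks. The average of $|\tr BG|^2$ over $B$ is the left side of \eqref{eq:m3}. The averages of $|\tr BM|^2$ and
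$|\av B|^2$ are $O(\|M\|_2^2)=O(1/\Gamma)$. Now apply \eqref{eq:m2}.
\end{proof}

\subsection{Eigenvalue statistics}
We use the following special case of a criterion of Bourgade and Huang.

\begin{theorem}[Theorem 1.9 in \cite{BH}, with $\beta=1$]\label{thm:BH}
Let $s_L(z)=b_L+\sum_i(x_i-z)^{-1}$, where $b_L\in\R$ and the $x_i$ are $N_L<\infty$ random real points. Suppose that for
each $k\ge0$, uniformly for $z,z_1,\dots,z_k$ in compact subsets of $\C\setminus\R$,
\[
\E\Big[\big(s_L(z)^2+1+s_L'(z)\big)\prod_{j=1}^ks_L(z_j)
+2\sum_{j=1}^k\partial_{z_j}\frac{s_L(z)-s_L(z_j)}{z-z_j}\prod_{l\ne j}s_L(z_l)\Big]\to0 .
\]
Then $\sum_i\delta_{x_i}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$.
\end{theorem}

\begin{proposition}\label{prop:sine}
The process $\sum_i\delta_{\lambda_i}$ converges in distribution to $\Xi$. For each fixed $y\ge1$, the function
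$s(z):=\tr G(z)-\Re\tr M$ satisfies
\begin{equation}\label{eq:conc}
\limsup_{L\to\infty}\E|s(\ii y)-\ii\pi|^2\le Cy^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
Write $G=G(z)$, $G_j=G(z_j)$ and $\fs:=\tr(G-M)=s(z)-\ii\fm$. Let $F:=\prod_js(z_j)$, and let $F_j$ be this product
without its $j$th factor. The identity $G-M=-M(V+\cS[M]-z)G$ holds in both half-planes. Integration by parts gives
\begin{equation}\label{eq:loop0}
\E\,\fs F=\E\big[F\tr M(\cS[G-M]+\cT[G]+z)G\big]+\sum_j\E\big[F_j\,\cC(GM,G_j^2)\big].
\end{equation}
By \eqref{eq:Mreg} and \eqref{eq:ward},
\[
\fc:=\sum_\alpha\av{P_\alpha}\av{\Gamma MP_\alpha}=\frac{\tr M\cS[\Im M](M-M^*)}{2\ii\fm^2}=\frac\ii{2\fm}+O_\prec(\Gamma^{-1/20}).
\]
By \eqref{eq:m2} and \eqref{eq:Mreg},
\[
\tr M\cS[G-M]G=\sum_\alpha\tr(P_\alpha(G-M))\tr(\Gamma MP_\alpha G)\simeq\fc\,\fs^2 .
\]
Since $M$ is block diagonal, the sums over $n$ in $\cT$ and $\cC$ are negligible by \eqref{eq:m3}. Then \eqref{eq:m1} gives
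\[
\tr M\cT[G]G\simeq\fc\tr G^2=\fc\,s'(z),\qquad\cC(GM,G_j^2)\simeq2\fc\tr GG_j^2 .
\]
Also $\tr MG\prec\Gamma^{-1/2}$. We divide \eqref{eq:loop0} by $\fc$ and use $\fs^2+2\ii\fm\fs=s(z)^2+\fm^2$. The result is
\begin{equation}\label{eq:loop}
\E\Big[(s(z)^2+\fm^2+s'(z))F+2\sum_jF_j\tr GG_j^2\Big]\to0 .
\end{equation}
Here $\tr GG_j^2=\partial_{z_j}\frac{s(z)-s(z_j)}{z-z_j}$. So Theorem~\ref{thm:BH} applies to $\fm^{-1}s(\cdot/\fm)$, whose poles are the
$\fm\lambda_i$. As $\fm\to\pi$, the first assertion follows.

For the second we argue as in \cite{BMP}. Let $z=\ii y$ and $U:=s(z)^2+\fm^2$. Apply \eqref{eq:loop}, by linearity, to
$F=\overline U=s(\bar z)^2+\fm^2$. Since $\|G\|_2^2\le|s|/y$ and $\|G\|\le1/y$,
\[
\E|U|^2\le y^{-1}\E|s||U|+4y^{-2}\E|s|^2+o(1).
\]
With $|s|^2\le|U|+\fm^2$ and Young's inequality, this yields $\E|U|^2\le Cy^{-2}+o(1)$. Finally,
$|U|\ge\fm|s-\ii\fm|$ because $\Im s\ge0$.
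\end{proof}

\section{The law of the field}\label{sec:law}
\subsection{Return to the cavity}
Let $B^{\ell\ell'}$ be the real block diagonal matrix with blocks $\bj_{\ell'}(n)\bj_\ell(n)^\top$. It is regular by \eqref{eq:j}.

\begin{lemma}\label{lem:rad}
We have $\cG^{\rm far}_{\ell\ell'}+\tr B^{\ell\ell'}M\to\cG^{\rm rad}_{\ell\ell'}$. In particular, $\pi\av{B^{\ell\ell'}}\to\Im\cG^{\rm rad}_{\ell\ell'}$.
\end{lemma}
\begin{proof}
By \eqref{eq:Mreg} and $\|\sW_K\sJ_\ell\|\prec1$, the left side is $\cG^0_{\ell\ell'}(\ii\Gamma)+o(1)$. Let $\phi$ be a Lipschitz cutoff which is
supported in $[\frac12,2]$ and equals one near $1$. Split $\cG^0$ using $\phi(\cA)$ and $1-\phi(\cA)$. The second part is
Lipschitz in $w$ near $1$. By \eqref{eq:j} and \eqref{eq:count}, at the points $\ii\Gamma$ and $\zeta_*$ the first part is a finite sum
of terms $\cZ_{\beta,F}$, up to $O(L^{-1/2})$. Lemma~\ref{lem:equi} thus gives $\cG^0(\ii\Gamma)-\cG^0(\zeta_*)\to0$.

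With $w=1+\ii L^{-1/2}$,
\[
\cG^0_{\ell\ell'}(\zeta_*)=\ii\int_0^\infty e^{\ii tw}\big((\bJ_\ell,0),e^{-\ii t\cA}(\bJ_{\ell'},0)\big)\,\dd t .
\]
By finite propagation speed, the integrand for $t\le cL$ is that of free space if $\hat x_\ell=\hat x_{\ell'}$, and is zero
otherwise. Later times contribute $O(L^{1/2}e^{-c\sqrt L})$. Hence $\cG^0(\zeta_*)\to\cG^{\rm rad}$.
\end{proof}

\begin{lemma}\label{lem:transfer}
For fixed $z$ with $\Im z>0$, and for $f\in C_c^1(\R)$, we have in probability
\[
\cG_{\ell\ell'}(z)-\cG^{\rm far}_{\ell\ell'}-\bj_\ell^\top G(z)\bj_{\ell'}\to0,\qquad\Xi_L(f)-\sum_if(\lambda_i)\to0 .
\]
\end{lemma}
\begin{proof}
Let $R=\Gamma L^\delta$ with $\delta>0$ small, and let $\sW$ and $H_0$ be the restrictions of $\sW_R$ and $\sH$ to the window. By
Lemma~\ref{lem:weights} and \eqref{eq:had}, $\|\sW(H-H_0)\sW\|\le1/4$ with overwhelming probability. For $|z|\le C$,
the identity $(H_0-\ii R)G=I-(H-H_0+\ii R-z)G$ then gives
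\[
\|\sW^{-1}Gv\|\lesssim\|\sW v\|+\sqrt R\,\|Gv\|\qquad\text{for all }v .
\]
Hence $\|G\sW^{-1}\|=\|\sW^{-1}G\|\lesssim\sqrt R(1+\|G\|)$. Applying the inequality once more, we get
$\|\sW^{-1}G\sW^{-1}\|\lesssim R(1+\|G\|)$. By Proposition~\ref{prop:eff} and \eqref{eq:count},
\[
\|\sW\cE\sW\|+\|\sW(\tilde\bj_\ell-\bj_\ell)\|\prec\kappa^3K^{-1/2},\qquad\|\sW\bj_\ell\|\prec1 .
\]
A Neumann series in \eqref{eq:schur} now bounds the first difference by $O_\prec(R^2\kappa^3K^{-1/2})$. This tends to zero,
because $\kappa^7K^{-1/2}\le L^{-3/1000}$.

The same bounds show that $H-z+t\cE(z)$ is invertible for $0\le t\le1$, if $|z|\le C$ and $z$ lies outside the
$L^{-1/1000}$-neighbourhood of the spectrum of $H$. By \eqref{eq:dos}, the components of this neighbourhood which meet
$[-C/2,C/2]$ have diameter $O_\prec(L^{-1/1000})$ and contain $O_\prec(1)$ eigenvalues in total. By the argument principle, each
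of them contains equally many zeros of $\det(H-z)$ and of $\det(H-z+\cE(z))$. The latter zeros are the atoms of $\Xi_L$. Their
multiplicities agree, since the resolvent in \eqref{eq:G} has only simple poles by self-adjointness.
\end{proof}

\subsection{The random coupling model}
\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:shape} hold with $0<\gamma\le10^{-3}$. There are sets $\mathfrak A_L\subset[1,2]^3$, with measure tending to
one, such that the following holds whenever $L\to\infty$ and $a=a(L)\in\mathfrak A_L$. For any fixed $z_1,\dots,z_k$ with
$\Im z_j\ge0$, the quantities of Problem~\ref{prob:cav} and Definition~\ref{def:rcm} satisfy
\[
\big(\Xi_L,\cG(z_1),\dots,\cG(z_k)\big)\longrightarrow\big(\Xi,\cG^{\rm RCM}(z_1),\dots,\cG^{\rm RCM}(z_k)\big)
\]
in distribution. Jointly with this, the eigenfrequencies and mode amplitudes converge as point processes:
\[
\sum_i\delta_{(\varrho(\omega_i-1),\,\bv_i\bv_i^\top)}\longrightarrow\sum_i\delta_{(\xi_i,\,\bg_i\bg_i^\top)} .
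\]
\end{theorem}
\begin{proof}
In the first two steps all $z_j$ are nonreal. By Lemma~\ref{lem:transfer} we may work with $H$. Let $\varsigma$ multiply the
blocks by independent uniform signs $\varsigma_n$, which are independent of $H$. Then $\varsigma H\varsigma$ has the law of $H$ and the same
eigenvalues. So it suffices to study the $\lambda_i$ together with
\[
\cG^{\rm far}+\frac1\pi\sum_i\frac{\tilde\bv_i\tilde\bv_i^\top}{\lambda_i-z},\qquad
\tilde\bv_{i,\ell}:=\sqrt\pi\sum_{n\in\cN}\varsigma_n\,\psi_i(n)\cdot\bj_\ell(n).
\]

\emph{Step 1: the terms with $|\lambda_i|\le R$.} Fix $R$. Given $H$, the covariance of $\tilde\bv_{i,\ell'}$ and $\tilde\bv_{i',\ell}$ is
$\pi\psi_i^\top B^{\ell\ell'}\psi_{i'}$. By Proposition~\ref{prop:eth} and Lemma~\ref{lem:rad}, it tends in probability to
$\delta_{ii'}\Im\cG^{\rm rad}_{\ell\ell'}$, uniformly over these indices. By \eqref{eq:m3}, also in probability,
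\[
\max_n|\psi_i(n)|^2\le(1+R^2)\max_n\|G_{nn}(\ii)\|\to0 .
\]
Lindeberg's theorem, applied conditionally on $H$, shows that the $\tilde\bv_i$ are asymptotically independent Gaussian
vectors whose law does not depend on $H$. By Proposition~\ref{prop:sine}, the eigenvalue process and the truncated sum
converge jointly to $\Xi$ and the truncated sum in \eqref{eq:rcm}.

\emph{Step 2: the terms with $|\lambda_i|>R$.} We show that, together with $\cG^{\rm far}$, they tend to $\Re\cG^{\rm rad}$ in probability
as $L\to\infty$ and then $R\to\infty$. They form a quadratic form in the signs. For $R\ge2|z|$, its variance given $H$ is
at most a multiple of
\[
\|G(z)E_R^\perp\|_2^2\lesssim R^{-1}\Im s(\ii R),
\]
which is negligible by \eqref{eq:conc}. With $B=B^{\ell\ell'}$, its mean given $H$ is $\tr BG(z)E_R^\perp$. By \eqref{eq:m2},
Proposition~\ref{prop:eth} and $\Im\tr BM=\fm\av B$,
\[
\tr BG(z)E_R^\perp\simeq\Re\tr BM+\av B\,s_R(z),\qquad s_R(z):=s(z)-\sum_{|\lambda_i|\le R}\frac1{\lambda_i-z}.
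\]
By Lemma~\ref{lem:rad}, it remains to show that $s_R(z)$ is negligible.

Put $y:=\sqrt R$. Then $|s_R(z)-s_R(\ii y)|\lesssim R^{-1/2}\Im s(\ii R)$. By \eqref{eq:conc}, this is negligible and $s(\ii y)$ tends to
$\ii\pi$ in the iterated limit. The finite sum in $s_R(\ii y)$ converges in distribution to $\sum_{|\xi_i|\le R}(\xi_i-\ii y)^{-1}$. This
sum has mean $2\ii\arctan(R/y)\to\ii\pi$, and its variance is $O(1/y)$ by \eqref{eq:var}. So $s_R(z)$ is negligible, and the
first assertion holds for nonreal $z_j$.

\emph{Step 3: modes and real $z$.} By the spectral theorem in $\D$, the matrix $\cG$ is the Stieltjes transform of a positive
matrix measure. On $(-\varrho,\infty)$ this measure is $\pi^{-1}\sum_i\bv_i\bv_i^\top\delta_{\varrho(\omega_i-1)}$. By Skorokhod's theorem, we may assume
that $\Xi_L$ and the values of $\cG$ on a countable dense subset of the upper half-plane converge almost surely. For Herglotz
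functions this implies locally uniform convergence, and vague convergence of the measures. Since $\Xi$ is simple, the
individual residues converge. This is the second assertion.

A fixed real $z$ is almost surely not an atom of $\Xi$. A disc around it then contains no pole of $\cG$ for large $L$, and
$\|\cG\|\le C\|\cG(\ii)\|$ on a smaller disc. Vitali's theorem gives convergence at $z$.
\end{proof}

\begin{remark}
The antenna profiles are arbitrary. So the second assertion says that near an interior point the modes
$|\Dn|^{1/2}\bE^{(i)}$ converge, up to sign and in finite-dimensional distributions, to independent Gaussian fields with covariance
\[
\frac1{8\pi}\int_{\mathbb S^2}(I-\theta\theta^\top)\,e^{\ii\theta\cdot(x-x')}\,\dd\theta .
\]
This is Berry's conjecture for the present ensemble. The theorem also holds if $a$ is random with a fixed density
and independent of $\by$, since then $\mathbb P(a\in\mathfrak A_L)\to1$.
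\end{remark}

\subsection{Sharpness of the threshold}
\begin{theorem}\label{thm:below}
Let Assumption~\ref{ass:shape} hold with $\gamma<0$, and let $a\in\mathfrak A_L$. For fixed $z$ with $\Im z>0$, and for
$f\in C_c^1(\R)$, we have in probability
\[
\cG(z)-\cG^0(z)\to0,\qquad\Xi_L(f)-2\sum_{n\in\cN}f(d_n)\to0 .
\]
Thus the impedance is asymptotically deterministic, and no subsequence of $\Xi_L$ converges to $\Xi$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:weights} gives $\|\sW_1\sV\sW_1\|\prec\kappa$ and $\|\sW_1\sJ_\ell\|\prec1$. A Neumann series in \eqref{eq:G} yields
$\cG(z)-\cG^0(z)\prec\kappa$. It also shows that $\sH-z+tw\sV$ is invertible for $0\le t\le1$, if $|z|\le C$ and $z$ has distance at least
$\kappa^{1/2}$ from the spectrum of $\sH$. The Riesz projections of $(I-t\sV/\varrho)^{-1}\cA$ are continuous in $t$. So the
number of eigenvalues in each cluster does not depend on $t$. By \eqref{eq:count}, a bounded interval contains $O_\prec(1)$ of
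the $d_n$, and each index contributes a double eigenvalue. The second limit follows. Every limit point of $\Xi_L$ then has
even multiplicities, whereas $\Xi$ is simple.
\end{proof}

\section{Conclusions and future work}\label{sec:concl}
For a generic box with weakly rough walls, the high-frequency field has the law predicted by the random coupling
model, for every fixed ratio of damping to mode spacing. The shape depends on about $L^2$ parameters, yet the limit does
not involve $a$, $\gamma$ or $\varphi$. The only field computation needed to sample it is the free-space matrix $\cG^{\rm rad}$.

The result has definite limits. The roughness is scaled with the wavelength, so the conjectures of \cite{BGS,Berry} for
one fixed chaotic cavity are not addressed. The bound $\gamma\le10^{-3}$ comes from Lemmas~\ref{lem:sidon} and~\ref{lem:transfer}.
It has not been optimized, and we expect the same law for much rougher walls. The proof also uses the rectangular
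nominal domain, the Gaussian distribution of the parameters, and the flatness of the roughness spectrum on the resonant
band. Removing these assumptions remains open, as does a rate of convergence.

\end{document}
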